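\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.0in]{geometry}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\rG}{{\rm G}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Failure of global Torelli for $\rG_2$-manifolds]{Failure of global Torelli for $\rG_2$-manifolds\\ and the heterotic $\rG_2$ flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

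\begin{abstract}
We study which cohomology classes contain a torsion-free $\rG_2$-structure, and how many they contain. We show that the global Torelli theorem fails for compact manifolds with holonomy $\rG_2$, even on one connected component of the moduli space: a generic period $[\varphi]$, or $[\star\varphi]$, can be shared by infinitely many deformation equivalent metrics of different volumes. On $2$-connected $\rG_2$-manifolds with torsion-free cohomology and $b_3\geq 4$, we determine the images of both period maps up to a discrete set of rays. This addresses two questions of Joyce. On these manifolds, every coclosed $\rG_2$-structure which is homotopic to a torsion-free one, and whose class is not proportional to $p_1$, can be deformed within its class to infinitely many non-isometric torsion-free structures. We prove that these are dynamically stable for the heterotic $\rG_2$ flow, and deduce that the flow fails to converge for some initial data in each such deformation class.
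\end{abstract}

\maketitle

\section{Introduction}

The main geometric flows designed to find torsion-free $\rG_2$-structures preserve a cohomology class. Bryant's Laplacian flow \cite{Bryant} fixes the class of a closed three-form $\varphi$. The coflow of Karigiannis, McKay, and Tsui \cite{KMT} and its modification by Grigorian \cite{Grigorian} fix the class of $\psi=\star\varphi$. Recently, Garcia-Fernandez, Moreno, Payne, and Streets \cite{GMPS} introduced the \emph{heterotic $\rG_2$ flow} for a $\rG_2$-structure and a dilaton $\phi$ (see also \cite{KPS,LLM}),
\begin{equation}\label{eq:flow}
\begin{split}
\partial_t(e^{-4\phi}\psi)&=-dH_\varphi-\tfrac73 d(\tau_0\varphi),\\
\partial_t\phi&=e^{4\phi}\left(\Delta\phi-\gamma|d\phi|^2+\tfrac14|\tau_3|^2-\sigma\tau_0^2\right).
\end{split}
\end{equation}
Here $\gamma,\sigma\in\bR$, the $\tau_i$ are the torsion forms, and $H_\varphi=\frac16\tau_0\varphi-\tau_1\lrcorner\psi-\tau_3$. For each \emph{balanced class} $\tau\in H^4(M,\bR)$, this flow is well posed on
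$$
\cC_\tau=\{(\varphi,\phi)\;|\;d(e^{-4\phi}\psi)=0,\ [e^{-4\phi}\psi]=\tau\}.
$$
For suitable $\gamma,\sigma$ its fixed points are torsion-free, and its nonsingular solutions subconverge to them.

The model for all of these flows is the theory of Yau and Cao \cite{Yau,Cao}: on a Calabi--Yau manifold, each K\"ahler class contains exactly one Ricci-flat metric, and the K\"ahler--Ricci flow finds it from any starting point. This suggests three questions. Which classes contain a torsion-free $\rG_2$-structure? Is that structure unique? If it exists, does the flow find it?

The first two are questions about periods. Let $M$ be a closed oriented $7$-manifold, and let $\cX$ be the space of torsion-free $\rG_2$-structures inducing its orientation, with the $C^\infty$ topology. Joyce proved that the period maps
$$
\cP_3(\varphi)=[\varphi]\in H^3(M,\bR),\qquad \cP_4(\varphi)=[\psi]\in H^4(M,\bR)
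$$
give local coordinates on the moduli space $\cX/{\rm Diff}_0(M)$. He pointed out that it was not known whether this space is connected, whether $\cP_3$ is injective on it, or what the image of $\cP_3$ is \cite[\S10.4]{Joyce}. Crowley, Goette, and Nordstr\"om \cite{CGN} showed that it can be disconnected, even modulo all diffeomorphisms, and Crowley, Goette, and Hertl \cite{CGH} found components which are not aspherical. To our knowledge the other two questions have remained open for holonomy $\rG_2$.

Our first main result shows that injectivity fails even on a single component.

\begin{thm}[cf.\ Section \ref{sec:torelli}]\label{t:A}
There is a closed simply connected $7$-manifold $M$ and a path component $\cX_0\subset\cX$, consisting of structures with holonomy $\rG_2$, with the following properties.
\begin{enumerate}
\item Let $k\in\{3,4\}$. Outside a countable union of hyperplanes, every class in the open set $\cP_k(\cX_0)$ is the period of infinitely many elements of $\cX_0$ with pairwise different volumes. In particular, their metrics are pairwise non-isometric.
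\item There are infinitely many pairwise non-isotopic elements of $\cX_0$ with the same pair of classes $([\varphi],[\psi])$.
\end{enumerate}
\end{thm}

The manifold is Kovalev's twisted connected sum built from two copies of $\CP^3$ \cite{Kovalev}. Our second result concerns existence. A necessary condition on the period is $\langle[\varphi]\cup p_1,[M]\rangle<0$, where $p_1=p_1(M)$. For a large class of manifolds, which includes the one above and many other twisted connected sums \cite{CHNP}, this condition is essentially sufficient.

\begin{thm}[cf.\ Section \ref{sec:image}]\label{t:B}
Let $M$ be a closed oriented $2$-connected $7$-manifold with torsion-free cohomology and $b_3\geq4$, and suppose that $\cX\neq\emptyset$.
\begin{enumerate}
\item There is a constant $D_0$ such that every class $x\in H^3(M,\bR)$ with $\langle x\cup p_1,[M]\rangle<0$ lies in $\cP_3(\cX)$, except possibly for multiples of integral classes $m$ with $|\langle m\cup p_1,[M]\rangle|\leq D_0$.
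\item Let $\tau\in H^4(M,\bR)\setminus\bR p_1$ and $\varphi\in\cX$. There are $\varphi_k\in\cX$, homotopic to $\varphi$ through $\rG_2$-structures, with $[\psi_k]=\tau$ and $\Vol(\varphi_k)\to\infty$.
\end{enumerate}
\end{thm}

The class $[\psi]$ is never a nonnegative multiple of $p_1$, so for $\cP_4$ only one ray is left undecided. We stress that Theorem \ref{t:B} produces no new isometry classes of metrics. It shows that those in any small open subset of the moduli space, suitably scaled and marked, already realize almost all periods.

Our last result answers the third question.

\begin{thm}[cf.\ Section \ref{sec:flow}]\label{t:C}
Let $M$ be as in Theorem \ref{t:B}, let $\tau\notin\bR p_1$, and let $\gamma,\sigma\in\bR$. Let $\cC$ be any path component of $\cC_\tau$ whose $\rG_2$-structures are homotopic to an element of $\cX$.
\begin{enumerate}
\item $\cC$ contains infinitely many pairwise non-isometric torsion-free $\rG_2$-structures with zero dilaton. Each is dynamically stable for \eqref{eq:flow}.
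\item $\cC$ contains an initial condition for which the solution of \eqref{eq:flow} does not converge smoothly to a torsion-free structure with constant dilaton, along any sequence of times, even modulo diffeomorphisms.
\end{enumerate}
\end{thm}

Thus the deformation which the flow is meant to produce always exists in this setting. However, the bounds assumed in the convergence theorem \cite[Corollary 1.4]{GMPS} do not hold a priori, even when a torsion-free structure is known to exist in the same component of $\cC_\tau$.

The proofs rest on one observation: the period maps are open and equivariant, while diffeomorphisms can act on cohomology with dense orbits. For Theorem \ref{t:A} we need such diffeomorphisms to preserve $\cX_0$. We obtain them as the monodromy of a family of twisted connected sums, in which a curve on a fixed K3 surface moves around a cusp. The use of dense orbits on a period domain is inspired by Verbitsky's work on hyperk\"ahler manifolds \cite{Verbitsky}. The non-uniqueness of Calabi--Yau attractor points found by Moore \cite{Moore} is a six-dimensional precedent for Theorem \ref{t:A}. Gluing constructions for $\rG_2$-manifolds with parameters appear in \cite{Nordstrom,CGH}, and we include a proof of the version we use. Stability for the Laplacian flow and for the modified coflow is due to Lotay--Wei \cite{LW} and Bedulli--Vezzoni \cite{BV}, respectively.

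\section{Preliminaries in \texorpdfstring{$\rG_2$}{G2}-geometry}

We follow the conventions of \cite{GMPS}. In particular, $d\varphi=\tau_0\psi+3\tau_1\wedge\varphi+\star\tau_3$, and $\pi_1,\pi_7,\pi_{27}$ are the type projections on three-forms and four-forms. The map $\Theta(\varphi)=\star_\varphi\varphi$ has the expansion
\begin{equation}\label{eq:Theta}
\Theta(\varphi+\xi)=\psi+\star J\xi-F(\xi),\qquad J=\tfrac43\pi_1+\pi_7-\pi_{27},
\end{equation}
where $F$ is a smooth fibrewise map vanishing to second order at $\xi=0$.

\subsection{Local structure of the moduli space}

\begin{thm}[{\cite[\S10.2 and Theorem 10.4.4]{Joyce}}]\label{t:joyce}
Let $M$ be closed and simply connected, and let $\varphi\in\cX$. Then $\varphi$ has holonomy $\rG_2$ and $\langle[\varphi]\cup p_1,[M]\rangle<0$. There is a smooth family $\varphi_x\in\cX$ through $\varphi$, parametrized by a neighbourhood of $[\varphi]$ in $H^3(M,\bR)$, with $[\varphi_x]=x$. Every element of $\cX$ sufficiently close to $\varphi$ is isotopic to some $\varphi_x$.
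\end{thm}

The following consequences go back to Joyce and Hitchin \cite{Joyce,Hitchin}.

\begin{lemma}\label{l:local}
In the setting of Theorem \ref{t:joyce}:
\begin{enumerate}
\item The class $[\psi_x]$ is also a local coordinate on the family $\varphi_x$.
\item In either coordinate, the volume is not constant on any open piece of an affine $2$-plane.
\item For each $\tau$, the volume takes at most countably many values on $\cP_4^{-1}(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $J$ commutes with the Hodge Laplacian, and the harmonic three-forms are $\bR\varphi\oplus\mathcal H^3_{27}$. Hence the derivative of $x\mapsto[\psi_x]$ sends a harmonic form $\xi$ to $[\star J\xi]$. This proves (1).

The first variation of the volume is $\frac13\int\dot\varphi\wedge\psi=\frac14\int\varphi\wedge\dot\psi$. Its Hessian is therefore $\frac13\int\langle\xi,J\xi\rangle$ in the first coordinate, and $\frac14\int\langle\xi,J^{-1}\xi\rangle$ in the direction $[\star\xi]$ of the second. Both forms have signature $(1,b_3-1)$, so neither vanishes on a $2$-plane. This proves (2).

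By (1), the volume is locally constant on the separable metrizable space $\cP_4^{-1}(\tau)$, which gives (3).
\end{proof}

\subsection{Homotopy classes and coclosed structures}

\begin{thm}[{\cite[Lemma 1.1, Theorem 1.8 and its proof]{CN1}}]\label{t:hprinciple}
Let $M$ be a closed simply connected spin $7$-manifold.
\begin{enumerate}
\item The homotopy classes of $\rG_2$-structures inducing the given orientation form a torsor over $H^7(M,\bZ)$, naturally with respect to orientation-preserving diffeomorphisms.
\item For each $\tau\in H^4(M,\bR)$, the inclusion of the coclosed $\rG_2$-structures with $[\psi]=\tau$ into all $\rG_2$-structures is a homotopy equivalence.
\end{enumerate}
\end{thm}

By (1), orientation-preserving diffeomorphisms act on homotopy classes by translations. In particular, commutators act trivially.

\subsection{Perturbation to torsion-free structures}

We use the following result \cite[Theorem 10.3.7]{Joyce}. There is a universal $\epsilon_1>0$ with this property. Let $\varphi$ be a closed $\rG_2$-structure on a closed manifold, and let $\chi,\xi$ be three-forms with $d^\star\chi=d^\star\varphi$, with $\xi$ exact, and with $|\chi|,|\xi|\leq\epsilon_1$. If
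\begin{equation}\label{eq:joyce}
d^\star\xi=d^\star\left(\chi+\tfrac13\langle\xi,\varphi\rangle\chi-\star F(\xi)\right),
\end{equation}
then $\varphi+\xi$ is torsion-free.

\begin{prop}\label{p:perturb}
Fix a positive lower bound for the injectivity radius, and upper bounds for $|\nabla^j\Rm|$ and $|\nabla^j\varphi|$, $j\leq10$. There are $\epsilon,C>0$ with the following property. To each closed $\rG_2$-structure $\varphi$ on a closed manifold obeying these bounds, and each smooth $\chi$ with $d^\star\chi=d^\star\varphi$ and $\|\chi\|_{H^5}<\epsilon$, one can assign a torsion-free structure $\widehat\varphi$ such that
$$
[\widehat\varphi]=[\varphi],\qquad \|\widehat\varphi-\varphi\|_{C^0}\leq C\|\chi\|_{H^5}.
$$
The assignment commutes with diffeomorphisms and is continuous in the $C^\infty$ topology.
\end{prop}

\begin{proof}
Let $\Pi$ be the $L^2$-orthogonal projection onto exact three-forms. We have
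$$
d\Pi\zeta=0,\qquad d^\star\Pi\zeta=d^\star\zeta,\qquad \|\Pi\zeta\|_{L^2}\leq\|\zeta\|_{L^2}.
$$
Local elliptic estimates for $d+d^\star$ thus bound $\Pi$ on the Sobolev space $H^5$ in terms of the fixed bounds alone. The same is true of multiplication in $H^5$ and of the embedding $H^5\subset C^1$. So, for small $\epsilon$, the map
$$
\xi\longmapsto\Pi\left(\chi+\tfrac13\langle\xi,\varphi\rangle\chi-\star F(\xi)\right)
$$
is a contraction of a ball of fixed small radius in $H^5$. Its fixed point satisfies \eqref{eq:joyce} and $\|\xi\|_{H^5}\leq C\|\chi\|_{H^5}$. Set $\widehat\varphi=\varphi+\xi$.

The operator $\Pi$ depends continuously on the metric, since the kernel of the Hodge Laplacian has constant dimension. Hence $\xi\in H^5$ depends continuously on $(\varphi,\chi)$. Finally, \eqref{eq:joyce} and $d\xi=0$ form a quasilinear system with injective symbol, because $\xi$ and $\chi$ are uniformly small. Elliptic regularity gives locally uniform bounds for $\xi$ in every $H^m$, and continuity in $C^\infty$ follows by interpolation.
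\end{proof}

\section{A family of twisted connected sums}

\subsection{The building blocks}

We recall the matching used in \cite{Kovalev,CHNP}. Embed $\bZ h_+\oplus\bZ h_-$ primitively in the K3 lattice, with $h_\pm^2=4$ and $h_+\cdot h_-=0$. Choose a generic real class $\kappa$ orthogonal to $h_\pm$, with $\kappa^2=4$. By surjectivity of the K3 period map there is a hyperk\"ahler triple $(\omega_I,\omega_J,\omega_K)$ with classes $(h_+,h_-,\kappa)$. It defines a complex surface $S_+$ with K\"ahler form $\omega_I$ and holomorphic two-form $\omega_J+i\omega_K$. The rotated triple $(\omega_J,\omega_I,-\omega_K)$ defines a second surface $S_-$. The Picard group of $S_\pm$ is generated by the ample class $h_\pm$, so both surfaces are smooth quartics in $\CP^3$.

Write $S=S_+=\{f=0\}$. Choose affine coordinates $(x,y,u)$ on $\CP^3$, centred at a point $o\in S$, such that $(x,y,f)$ are local coordinates at $o$. Let $q(x,y,u)$ be a general homogeneous quartic. For $s=(a,b)\in\bC^2$, regard
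$$
h_s=y^2-x^3-ax-b+q
$$
as a section of $\mathcal O(4)$, and put
$$
V_s=\{wf=h_s\}\subset\CP^3\times\bC .
$$
The closure of $V_s$ in $\CP^3\times\CP^1$ is $Z_s=V_s\cup(S\times\{\infty\})$. If the curve $C_s=S\cap\{h_s=0\}$ is smooth, then $Z_s$ is the blow-up of $\CP^3$ along $C_s$. The point of this family is that the divisor at infinity does not depend on $s$.

\begin{lemma}\label{l:milnor}
There is a ball $B\subset\bC^2$ about $0$ such that, over the connected open set $B^*\subset B$ where $V_s$ is smooth, the following hold.
\begin{enumerate}
\item The $Z_s$ form a smooth fibre bundle. It contains a bundle of compact domains $W_s\subset V_s$, homotopy equivalent to $S^3\vee S^3$, and it is trivial outside their interiors. The trivialization can be taken to be the identity on $S\times\{\infty\}$ and to preserve $w$ nearby.
\item The intersection form on $H_3(W_s,\bZ)\cong\bZ^2$ is unimodular, and the monodromy group on this lattice is $\SL(2,\bZ)$.
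\end{enumerate}
\end{lemma}

\begin{proof}
The singular points of $Z_s$ are given by $f=h_s=0$ and $w\,df=dh_s$, so they correspond to those of $C_s$. Along $S\times\{\infty\}$ the function $1/w$ is a submersion. As $q$ varies, the curves $C_0$ span a linear system whose only base point is $o$. By Bertini's theorem, $Z_0$ is smooth away from $(o,0)$.

Near this point, in the coordinates $(x,y,f,w)$, the family is
\begin{equation}\label{eq:local}
wf-y^2+x^3+ax+b-q=0.
\end{equation}
Give $(x,y,f,w)$ the weights $(2,3,3,3)$. Then $wf-y^2+x^3$ has weight $6$, while $q$ has weighted order at least $8$. So $Z_0$ has an $A_2$ singularity, whose local algebra has basis $1,x$, and \eqref{eq:local} is a miniversal deformation of it.

Let $W_s$ be the part of $V_s$ in a Milnor ball, and take $B$ small. Outside the Milnor ball the family is a proper submersion over all of $B$. Ehresmann's theorem gives (1), using a connection which is trivial along $S\times\{\infty\}$ and tangent to the level sets of $w$ nearby. The Milnor lattice of $A_2$ has a basis of two vanishing spheres with intersection number $\pm1$, and the monodromy group is generated by their Picard--Lefschetz transvections \cite{AGV}. These generate $\SL(2,\bZ)$.
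\end{proof}

Write $w=e^{t+i\theta}$. Fix a product structure on a neighbourhood of $S\times\{\infty\}$ in $Z_0$, with $1/w$ as one factor. Lemma \ref{l:milnor} then identifies the ends of all $V_s$ with one half-cylinder $(t_0,\infty)\times S^1\times S$. On it we have the model Calabi--Yau structure
$$
\omega_\infty=dt\wedge d\theta+\omega_I,\qquad \Omega_\infty=(d\theta-i\,dt)\wedge(\omega_J+i\omega_K).
$$
Let $\varpi$ be a nowhere vanishing $\mathcal O(4)$-valued holomorphic three-form on $\CP^3$. Define a holomorphic volume form on $V_s$ by
$$
\Omega_s={\rm Res}\,\frac{\varpi\wedge dw}{wf-h_s}.
$$
It has a simple pole along $S\times\{\infty\}$, with residue $\pm{\rm Res}_S(\varpi/f)$ independent of $s$. After scaling $\varpi$ by a constant we therefore have $\Omega_s=\Omega_\infty+O(e^{-t})$, together with all derivatives, including those in $s$.

The next lemma is needed only for part (2) of Theorem \ref{t:A}.

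\begin{lemma}\label{l:zero}
There is a closed disc $D\subset B^*$ and a locally constant class $\delta\in H_3(W_s,\bZ)$, $s\in D$, such that $z(s)=\int_\delta\Omega_s$ is nonzero on $\partial D$ and has nonzero winding number there.
\end{lemma}

\begin{proof}
Consider first the model $wf=y^2-x^3-x-b$, with the form $f^{-1}df\wedge dx\wedge dy$. A one-cycle $c$ on the affine curve $E_b=\{y^2=x^3+x+b\}$ bounds a two-chain in $\bC^2$. The circles $|w|=|f|$ over this chain sweep out a three-cycle with period $\pm2\pi i\oint_cy\,dx$.

For real $b$ the curve $E_b$ is smooth, and the cubic has a single real root $r(b)$. Take $c$ homologous, in the compactified curve, to the real locus. The form $y\,dx$ is real and has no residue at its only pole, so $I(b)=\oint_cy\,dx$ is real. With a suitable orientation, and with $\rho=1+|b|^{1/3}$,
$$
I'(b)=\int_{r(b)}^\infty\frac{dx}{\sqrt{x^3+x+b}}\geq\int_\rho^\infty\frac{dx}{\sqrt{3x^3}}=\frac{2}{\sqrt{3\rho}}.
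$$
The right side is not integrable at $b=\pm\infty$. Hence $I$ has a simple real zero $b_*$. Let $D'\subset\bC$ be a small disc about $b_*$.

Now put $s=(\varepsilon^4,\varepsilon^6b)$ with $b\in D'$, and rescale $(x,y,f,w)$ by $(\varepsilon^2,\varepsilon^3,\varepsilon^3,\varepsilon^3)$. As $\varepsilon\to0$, the hypersurfaces \eqref{eq:local} converge smoothly on compact sets to the model. The forms $\varepsilon^{-5}\Omega_s$ converge to a nonzero constant multiple of the model form. The left side of \eqref{eq:local} has exactly two critical points in the Milnor ball, counted with multiplicity, and they converge to those of the model. So $s\in B^*$ for small $\varepsilon$. Transporting the three-cycle above to $W_s$, we find that $\varepsilon^{-5}z$ converges uniformly on $D'$ to a nonzero multiple of $I$. The claim follows.
\end{proof}

From now on we fix a compact path-connected set $K\subset B^*$ which contains $D$ and a set of loops generating $\pi_1(B^*)$.

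\subsection{Calabi--Yau metrics in the family}

We use the following results of Haskins, Hein, and Nordstr\"om \cite[Proposition 2.7 and Theorem 4.1]{HHN}. Let $(V,\omega)$ be an asymptotically cylindrical K\"ahler threefold with one end, and let $\mu>0$ be small. Denote by $C^{k,\alpha}_\mu$ the H\"older space of tensors decaying like $e^{-\mu t}$. Then the Laplacian maps $C^{k+2,\alpha}_\mu$ isomorphically onto the functions in $C^{k,\alpha}_\mu$ with zero integral. Moreover, if $G\in C^\infty_\mu$ and $\int(e^G-1)\omega^3=0$, there is a unique $v\in C^\infty_\mu$ with $\omega+i\partial\bar\partial v>0$ and $(\omega+i\partial\bar\partial v)^3=e^G\omega^3$.

\begin{prop}\label{p:CY}
There are $\mu>0$ and K\"ahler forms $\omega_s$ on $V_s$, $s\in K$, with $\frac16\omega_s^3=\frac i8\Omega_s\wedge\overline\Omega_s$. They depend continuously on $s$ in $C^\infty_{\rm loc}$, and on the end $\omega_s-\omega_\infty$ depends continuously on $s$ in every $C^{k,\alpha}_\mu$.
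\end{prop}

\begin{proof}
A K\"ahler form on a submanifold, lying in the restriction of a K\"ahler class, extends to a K\"ahler form in that class \cite[Proposition 2.1]{CGZ}. So $\omega_I$ extends to a K\"ahler form $\omega'$ on $\CP^3$. Let $\nu$ be an area form on $\bC$ which equals $dt\wedge d\theta$ for large $t$. The restriction of $\omega'+\nu$ to $V_s$ is K\"ahler and equals $\omega_\infty+O(e^{-t})$.

For large $R$ we have $\int_{t\leq R}\nu=2\pi R+c$, and the constant $c$ can be any real number. The fibres of $w$ are quartic surfaces, so
$$
\int_{V_s}\left(\tfrac16(\omega'+\nu)^3-\tfrac i8\Omega_s\wedge\overline\Omega_s\right)=\tfrac12\left(c-c(s)\right)\int_S\omega_I^2
$$
for a smooth function $c(s)$ independent of $\nu$. Choose $\nu$ with $c<\min_Kc(s)$, and a compactly supported form $\nu'\geq0$ on $\bC$ of integral one. Then
$$
\omega^0_s=\left(\omega'+\nu+(c(s)-c)\nu'\right)|_{V_s}
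$$
is a smooth family of asymptotically cylindrical K\"ahler forms satisfying the integral condition. The cited theorem gives solutions $\omega_s=\omega_s^0+i\partial\bar\partial v_s$.

To prove continuity at $s_0$, extend the trivialization of Lemma \ref{l:milnor} over $W_s$ for $s$ near $s_0$, and consider
$$
(s,v)\longmapsto\tfrac16(\omega_s^0+i\partial\bar\partial v)^3-\tfrac i8\Omega_s\wedge\overline\Omega_s,\qquad v\in C^{k+2,\alpha}_\mu.
$$
For $\mu<1$ this is a smooth map into the space of $C^{k,\alpha}_\mu$ six-forms with zero integral, by Stokes' theorem. Its derivative in $v$ at $(s_0,v_{s_0})$ is a multiple of the Laplacian, hence an isomorphism. The implicit function theorem gives a continuous family of solutions near $s_0$. Decaying solutions are unique by the maximum principle, so these are the $v_s$. By compactness of $K$ and elliptic regularity, one value of $\mu$ serves for all $s$ and $k$.
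\end{proof}

\subsection{Gluing and monodromy}

On $S^1\times V_s$, with circle coordinate $\vartheta$, we have the torsion-free $\rG_2$-structure
$$
\varphi_s=d\vartheta\wedge\omega_s+\re\Omega_s,\qquad \psi_s=\tfrac12\omega_s^2-d\vartheta\wedge\im\Omega_s.
$$
It is asymptotic to
$$
\varphi_\infty=d\vartheta\wedge dt\wedge d\theta+d\vartheta\wedge\omega_I+d\theta\wedge\omega_J+dt\wedge\omega_K.
$$
In the same way, construct one fixed Calabi--Yau threefold $V_-$ from $S_-$.

On the end, $\varphi_s-\varphi_\infty=d\eta_s$ with $\eta_s=-\int_t^\infty\partial_t\lrcorner(\varphi_s-\varphi_\infty)\,dt$, and similarly for $\psi_s$. Cutting off these primitives over $R-1\leq t\leq R$ gives closed forms which equal $\varphi_\infty$ and $\Theta(\varphi_\infty)$ for $t\geq R$. Do the same on $S^1\times V_-$. Truncate both halves at $t=R+1$, and identify the regions $R<t<R+1$ by
$$
(\vartheta,t,\theta)\longmapsto(\theta,\,2R+1-t,\,\vartheta)
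$$
and by the identity of the underlying K3 manifold. This map matches the two cylindrical structures. We obtain a fibre bundle over $K$ whose fibres $M_s$ carry a closed $\rG_2$-structure $\varphi_{s,R}$ and a closed four-form $\psi_{s,R}$.

The fibre $M$ is the twisted connected sum of \cite{Kovalev}. It is $2$-connected, with torsion-free cohomology and $b_3=155$ \cite[\S\S4, 7]{CHNP}.

\begin{prop}\label{p:family}
For large $R$, the fibres $M_s$ carry torsion-free structures $\widehat\varphi_s$ depending continuously on $s\in K$. For $c\in H_3(W_s,\bZ)$ varying in a locally constant way, we have
\begin{equation}\label{eq:periods}
\int_c\widehat\varphi_s=\re\int_c\Omega_s,\qquad \int_{S^1\times c}\Theta(\widehat\varphi_s)=-2\pi\im\int_c\Omega_s+O(e^{-\mu R}),
\end{equation}
locally uniformly in $s$.
\end{prop}

\begin{proof}
By Proposition \ref{p:CY}, the structures $\varphi_{s,R}$ have bounded geometry, uniformly in $s$ and $R$. The form $\chi=\varphi_{s,R}-\star\psi_{s,R}$ satisfies $d^\star\chi=d^\star\varphi_{s,R}$. It is supported in the two cut-off regions, and has $H^5$ norm $O(e^{-\mu R})$. Now apply Proposition \ref{p:perturb}. The formulae \eqref{eq:periods} hold because $\varphi_{s,R}=\varphi_s$ on $S^1\times W_s$, while $\widehat\varphi_s-\varphi_{s,R}$ is exact and $O(e^{-\mu R})$.
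\end{proof}

Fix such an $R$ and a base point in $K$, with fibre $M\supset S^1\times W$. Let $\cX_0$ be the path component of $\cX$ containing the structure on this fibre. Set
$$
A_3=H_3(W,\bR)\subset H_3(M,\bR),\qquad A_4=[S^1]\times H_3(W,\bR)\subset H_4(M,\bR).
$$
The intersection pairing of $A_3$ with $A_4$ in $M$ is, up to sign, the intersection form of $W$. It is therefore nondegenerate. This shows that $A_3$ and $A_4$ do inject, and that
\begin{equation}\label{eq:split}
H_3(M,\bR)=A_3\oplus A_4^\perp,\qquad H_4(M,\bR)=A_4\oplus A_3^\perp.
\end{equation}

\begin{prop}\label{p:monodromy}
For each $g\in\SL(H_3(W,\bZ))\cong\SL(2,\bZ)$ there is a diffeomorphism $f_g$ of $M$ with $f_g^*\cX_0=\cX_0$ which acts as $g$ on $A_3$ and $A_4$, and as the identity on $A_4^\perp$ and $A_3^\perp$.
\end{prop}

\begin{proof}
By Lemma \ref{l:milnor}, $g$ is the monodromy of a loop in $K$. The bundle $M_s$ is trivial outside $S^1\times W_s$. So the geometric monodromy $f_g$ can be taken to be the identity outside $S^1\times W$, and the product of ${\rm id}_{S^1}$ with a diffeomorphism of $W$ inside. Trivializing along the loop turns the structures $\widehat\varphi_s$ into a path in $\cX$ whose endpoints differ by $f_g$. Hence $f_g^*\cX_0=\cX_0$.

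The action on $A_3$ and $A_4$ is clear. The groups $H_3(S^1\times W,\bR)$ and $H_4(S^1\times W,\bR)$ are exactly $A_3$ and $A_4$. By Lefschetz duality, a class in $A_4^\perp$ or $A_3^\perp$ has zero image in the homology of $S^1\times W$ relative to its boundary. It is thus represented by a cycle outside the interior of $S^1\times W$, and so is fixed by $f_g$.
\end{proof}

\section{Failure of the global Torelli theorem}\label{sec:torelli}

We need a classical fact about the linear action of $\SL(2,\bZ)$.

\begin{lemma}\label{l:dense}
If the coordinates of $v\in\bR^2$ are linearly independent over $\mathbb Q$, then $\SL(2,\bZ)v$ is dense in $\bR^2$.
\end{lemma}

\begin{proof}
By the Euclidean algorithm, the orbit contains arbitrarily short vectors $(v_1,v_2)$, and $v_2\neq0$. It then contains $(v_1+kv_2,v_2)$ for all $k\in\bZ$. So its closure contains the first coordinate axis. By invariance, the closure contains every line of rational slope through the origin.
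\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
(1) Let $\varphi\in\cX_0$ and $x=\cP_k(\varphi)$. Suppose that $x$ does not vanish on any nonzero integral class in $A_k$. This excludes countably many hyperplanes.

Let $L\subset H^k(M,\bR)$ be the affine $2$-plane of classes which agree with $x$ on the summand complementary to $A_k$ in \eqref{eq:split}. Restriction to $A_k$ identifies $L$ with $\bR^2$. By Proposition \ref{p:monodromy}, the maps $f_g^*$ preserve $L$ and act on it by the linear action of $\SL(2,\bZ)$. By Lemma \ref{l:dense}, the classes $f_g^*x$ are dense in $L$.

By Theorem \ref{t:joyce} and Lemma \ref{l:local}, there is a disc $U\subset L$ about $x$ and a smooth family $\varphi^y\in\cX_0$, $y\in U$, with $\cP_k(\varphi^y)=y$ and with nonconstant volume. Whenever $y=f_g^*x\in U$, the structure $(f_g^{-1})^*\varphi^y$ lies in $\cX_0$, has period $x$, and has volume $\Vol(\varphi^y)$. These volumes are dense in a nontrivial interval.

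(2) Take $D$, $\delta$, and $z$ from Lemma \ref{l:zero}. By \eqref{eq:periods}, the continuous function
$$
s\longmapsto\int_\delta\widehat\varphi_s-\frac{i}{2\pi}\int_{S^1\times\delta}\Theta(\widehat\varphi_s)
$$
converges to $z$ uniformly on $D$ as $R\to\infty$. We choose $R$ so large that it has nonzero winding number on $\partial D$. It then vanishes at some point of $D$. Take this point as the base point, and let $\varphi\in\cX_0$ be the corresponding structure. Thus $[\varphi]$ vanishes on $\delta$, and $[\psi]$ vanishes on $S^1\times\delta$.

Since $z\not\equiv0$, we have $\delta\neq0$. So the transvection $g(c)=c+(c\cdot\delta)\delta$ has infinite order in $\SL(H_3(W,\bZ))$. By Proposition \ref{p:monodromy}, $f_g^*$ fixes both $[\varphi]$ and $[\psi]$. Hence the structures $(f_g^j)^*\varphi\in\cX_0$, $j\in\bZ$, all have the same pair of classes.

If two of them were isotopic, some isometry of $\varphi$ would act on $H_3(M,\bR)$ as a nonzero power of $f_g$. This is impossible. An isometry preserves both the integral lattice and the positive definite Hodge metric, so its action has finite order.
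\end{proof}

\begin{rmk}
The structures in (2) are isometric to each other, so this part says that the immersion $(\cP_3,\cP_4)$ of $\cX_0/{\rm Diff}_0(M)$ is not injective. We do not know whether two non-isometric structures can share both classes. They would necessarily have the same volume.
\end{rmk}

\section{The image of the period maps}\label{sec:image}

Let $M$ be as in Theorem \ref{t:B}. Put $\Lambda=H^4(M,\bZ)$, and note that $p_1\neq0$ by Theorem \ref{t:joyce}. Let $G\subset\GL(\Lambda)$ be the stabilizer of $p_1$, and let $\Gamma\subset G$ be the subgroup induced by orientation-preserving diffeomorphisms.

\begin{lemma}\label{l:index}
The index of $\Gamma$ in $G$ is at most $28$. In particular, $g^N\in\Gamma$ for all $g\in G$, where $N=28!$.
\end{lemma}

\begin{proof}
By the classification of $2$-connected $7$-manifolds \cite{Wilkens}, \cite[Theorem 1.2]{CN2}, each $g\in G$ is induced by an orientation-preserving diffeomorphism $M\#\Sigma\to M$, for one of the $28$ homotopy $7$-spheres $\Sigma$. Two elements arising from the same $\Sigma$ lie in the same coset of $\Gamma$.
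\end{proof}

The sets $\cP_3(\cX)$ and $\cP_4(\cX)$ are nonempty, open, and invariant under $\Gamma$ and positive scalings.

\begin{proof}[Proof of Theorem \ref{t:B}]
(1) By Poincar\'e duality, $H^3(M,\bR)={\rm Hom}(\Lambda,\bR)$. Choose a basis $e_0,\dots,e_n$ of $\Lambda$ such that $p_1$ is a negative multiple of $e_0$, and write $x_j=x(e_j)$. The half-space in question is $x_0>0$. Identify its rays with the points of $\{x_0=1\}=\bR^n$. Then $G$ acts on $\bR^n$ as $\GL(n,\bZ)\ltimes\bZ^n$, and $\cP_3(\cX)$ becomes a nonempty open $\Gamma$-invariant set $U$.

By Lemma \ref{l:index}, $\Gamma$ contains the maps $x_j\mapsto x_j+N$ and $x_j\mapsto x_j+Nx_i$, for distinct $i,j\geq1$. Let $x\notin\mathbb Q^n$, say with $x_1$ irrational. Since $N\bZ+N\bZ x_1$ is dense in $\bR$, the closure of $\Gamma x$ contains all points $(x_1,y_2,\dots,y_n)$. Taking $y_2$ irrational and repeating the argument with the first coordinate, we see that $\Gamma x$ is dense. Hence $x\in U$.

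The set $U'=\bigcap_{g\in G}gU$ is a finite intersection. So it is open and $G$-invariant, and it contains $\bR^n\setminus\mathbb Q^n$. The rational points with exact common denominator $d$ form a single $G$-orbit, because $\SL(n,\bZ)$ acts transitively on unimodular vectors in $(\bZ/d)^n$. Fix an irrational number $\alpha$ and put $j=\lfloor\alpha d\rfloor$. The point $(j,j+1,j,\dots,j)/d$ has exact denominator $d$, and it tends to $(\alpha,\dots,\alpha)\in U'$ as $d\to\infty$. Therefore $U'$ contains every rational point of sufficiently large denominator. The remaining rays are spanned by integral classes $m$ with $m(e_0)$ bounded.

(2) After a small deformation and a scaling of $\varphi$, which do not change its homotopy class, we may assume that $v=[\psi]$ is integral and is not in the plane spanned by $p_1$ and $\tau$. Then $p_1,v,\tau$ are linearly independent. So there is $\ell\in{\rm Hom}(\Lambda,\bZ)$ with
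$$
\ell(p_1)=\ell(v)=0,\qquad \ell(\tau)>0.
$$
Since $b_3\geq4$, we can choose $v'\in\ker\ell$ independent of $p_1$ and $v$, and then $\ell'\in{\rm Hom}(\Lambda,\bZ)$ with $\ell'(p_1)=\ell'(v)=0$ and $\ell'(v')>0$. The transvections $1+Nv\otimes\ell'$ and $1+Nv'\otimes\ell$ lie in $\Gamma$, and their commutator is
$$
g=1+c\,v\otimes\ell,\qquad c=N^2\ell'(v')>0.
$$
Hence $g=f^*$, where $f$ is a commutator of orientation-preserving diffeomorphisms. By Theorem \ref{t:hprinciple}(1), $f$ preserves every homotopy class of $\rG_2$-structures.

Put $\lambda_k=kc\,\ell(\tau)$. Then $\lambda_k^{-1}g^k\tau=v+\lambda_k^{-1}\tau\to v$. By Lemma \ref{l:local}(1), for large $k$ there are $\varphi'_k\in\cX$ converging to $\varphi$ with $\cP_4(\varphi'_k)=\lambda_k^{-1}g^k\tau$. The structures
$$
\varphi_k=\lambda_k^{3/4}(f^{-k})^*\varphi_k'
$$
are torsion-free and homotopic to $\varphi$. They satisfy $[\psi_k]=\tau$ and $\Vol(\varphi_k)=\lambda_k^{7/4}\Vol(\varphi_k')\to\infty$.
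\end{proof}

\section{Consequences for the heterotic \texorpdfstring{$\rG_2$}{G2} flow}\label{sec:flow}

In this section we replace $\varphi$ by the coclosed structure $e^{-3\phi}\varphi$, which we again denote by $\varphi$. This identifies $\cC_\tau$ with the product of $C^\infty(M)$ and the space of coclosed structures with $[\psi]=\tau$. For a coclosed structure $H_\varphi=\frac76\tau_0\varphi-\star d\varphi$. By \cite[Lemma 4.3]{GMPS}, the flow \eqref{eq:flow} therefore becomes
\begin{equation}\label{eq:coflow}
\begin{split}
\partial_t\psi&=d\left(e^{2\phi}\left(\star d\varphi-\tfrac72\tau_0\varphi\right)\right)+\mathcal L_X\psi,\qquad X=e^{2\phi}\nabla\phi,\\
\partial_t\phi&=e^{2\phi}\left(\Delta\phi+(5-\gamma)|d\phi|^2+\tfrac14|\tau_3|^2-\sigma\tau_0^2\right).
\end{split}
\end{equation}
We call $(\varphi,\phi)$ a \emph{torsion-free pair} if $\varphi$ is torsion-free and $\phi$ is constant.

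\subsection{Dynamic stability}

Let $T$ be the full torsion tensor, and let $Q=|\Rm|+|T|^2+|\nabla T|+|\phi|$, computed for the structure $e^{3\phi}\varphi$. We use three results of \cite{GMPS}: short-time existence and uniqueness (Theorem 1.1); the Shi-type estimates, by which a bound on $Q$ controls all derivatives of $\Rm$, $T$, and $\phi$ after a definite time (Theorem 1.3); and the differential inequalities for these derivatives (Section 5).

They have two standard consequences, as for the Ricci flow. First, a solution continues as long as $Q$ is bounded (see also \cite{LLM}). Second, on compact time intervals the solution depends continuously on its initial data in $C^\infty$. Indeed, the maximum principle bounds $Q$ for a time depending only on its initial supremum. On that interval, the maximum principle and the Shi-type estimates bound all derivatives in terms of initial ones. Continuity then follows from Arzel\`a--Ascoli and uniqueness, and one iterates in time.

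\begin{prop}\label{p:stable}
Let $(\bar\varphi,\bar\phi)$ be a torsion-free pair on a closed manifold, and let $\epsilon>0$. There is a $C^\infty$-neighbourhood $\mathcal N$ of $(\bar\varphi,\bar\phi)$, among pairs with $\varphi$ coclosed, such that every solution of \eqref{eq:coflow} starting in $\mathcal N$ exists for all time, stays $\epsilon$-close to $(\bar\varphi,\bar\phi)$ in $C^2$, and converges smoothly to a torsion-free pair.
\end{prop}

\begin{proof}
We may assume that $\epsilon$ is small. We first work on a time interval where the solution is $\epsilon$-close to $(\bar\varphi,\bar\phi)$ in $C^2$, so that all constants are uniform. Put
$$
\beta=d\varphi,\qquad \varrho=d\star\beta,\qquad e=|\beta|^2+|d\phi|^2,\qquad E=\int_Me.
$$
The decomposition of $dH_\varphi$ in \cite[Proposition 2.5]{GMPS}, applied to a coclosed structure, gives $\pi_7dH_\varphi=-\frac7{12}d\tau_0\wedge\varphi$ and $\pi_1dH_\varphi=O(e)$. Since $\star\beta=\frac76\tau_0\varphi-H_\varphi$, we obtain
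$$
\pi_7\varrho=\tfrac74d\tau_0\wedge\varphi,\qquad \pi_1\varrho=O(e).
$$
Thus $(\partial_t-\mathcal L_X)\psi=e^{2\phi}(\pi_{27}\varrho-\pi_7\varrho)+O(e)$. By \eqref{eq:Theta} and \eqref{eq:coflow},
$$
(\partial_t-\mathcal L_X)\varphi=-e^{2\phi}\star\varrho+O(e),\qquad (\partial_t-\mathcal L_X)\phi=e^{2\phi}\Delta\phi+O(e).
$$
The Lie derivatives do not affect the diffeomorphism invariant quantity $E$. Integrating by parts and using $d^\star\beta=\star\varrho$, we find
\begin{align*}
E'&\leq-2\int_Me^{2\phi}\left(|\varrho|^2+(\Delta\phi)^2\right)+C\int_Me\left(|\varrho|+|\Delta\phi|+e\right)\\
&\leq-c\int_M\left(|d^\star\beta|^2+|d^\star d\phi|^2\right)+C(\sup e)E.
\end{align*}
Both $\beta$ and $d\phi$ are exact, so the last integral is at least $\lambda E$. Here $\lambda$ is a lower bound for the first positive Hodge eigenvalue, uniform for metrics close to that of $\bar\varphi$. Since $\sup e=O(\epsilon^2)$, we conclude that $E(t)\leq E(0)e^{-c't}$ for some $c'>0$.

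By continuous dependence, we may shrink $\mathcal N$ so that the solution exists and is $\epsilon/4$-close to $(\bar\varphi,\bar\phi)$ in $C^2$ on $[0,1]$. For $t\geq1$, as long as it remains $\epsilon$-close, the Shi-type estimates on $[t-1,t]$ bound all derivatives of $\Rm$, $\beta$, and $d\phi$. Interpolating these bounds with the decay of $E$ gives
$$
\|\partial_t(\varphi,\phi)\|_{C^k(g_t)}\leq C_kE(0)^{1/4}e^{-c't/4}\qquad\text{for all }k.
$$
Shrinking $\mathcal N$ again makes $E(0)$ so small that the total $C^2$ displacement after $t=1$ is less than $\epsilon/4$. The solution therefore never leaves the $\epsilon$-neighbourhood, and it exists for all time. The same estimates give smooth convergence, and the limit has $E=0$.
\end{proof}

\subsection{Nonconvergent solutions}

\begin{proof}[Proof of Theorem \ref{t:C}]
By Theorem \ref{t:B}(2), there are torsion-free structures $\varphi_k$ with $[\psi_k]=\tau$ and pairwise different volumes, lying in the homotopy class determined by $\cC$. By Theorem \ref{t:hprinciple}(2), all pairs $(\varphi_k,0)$ belong to $\cC$. Together with Proposition \ref{p:stable}, this proves (1).

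Let $\mathcal U\subset\cC$ be the set of initial data whose solution converges smoothly to a torsion-free pair along some sequence of times, modulo diffeomorphisms. After a diffeomorphism, such a solution enters a neighbourhood $\mathcal N$ as in Proposition \ref{p:stable}. So it exists for all time and converges smoothly, with no need for subsequences or diffeomorphisms, to a torsion-free pair $(\varphi_\infty,\phi_\infty)$ with $[\psi_\infty]=\tau$.

Define $\mathcal V\colon\mathcal U\to\bR$ by $\mathcal V=\Vol(\varphi_\infty)$. Apply Proposition \ref{p:stable} at $(\varphi_\infty,\phi_\infty)$ with arbitrarily small $\epsilon$, and use continuous dependence up to a large finite time. This shows that $\mathcal U$ is open and that $\mathcal V$ is continuous. By Lemma \ref{l:local}(3), $\mathcal V$ takes only countably many values, so it is constant along every path in $\mathcal U$.

The pairs $(\varphi_k,0)$ are stationary, and $\mathcal V$ takes different values on them. Hence every path in $\cC$ joining two of them leaves $\mathcal U$. This proves (2).
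\end{proof}

\begin{rmk}
On the manifold of Theorem \ref{t:A}, and for generic $\tau\in\cP_4(\cX_0)$, the competing limits can be chosen to be deformation equivalent through torsion-free structures. The argument does not decide whether the solutions in Theorem \ref{t:C}(2) become singular in finite time or degenerate at infinite time. It does not apply directly to the Laplacian flow, since we do not know whether the structures of Theorem \ref{t:A}(1) with equal $[\varphi]$ can be joined by closed $\rG_2$-structures in that class.
\end{rmk}

\end{document}
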